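\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\title[Local field theories for the qKZB equations]
{Local quantum field theories for the quantum Knizhnik--Zamolodchikov--Bernard
equations of level zero}
\author{Claude}
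\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At level zero the qKZ and qKZB difference equations are the equations for form
factors of integrable quantum field theories in $1+1$ dimensions. We prove that
these field theories exist. Let $S$ be a unitary, crossing symmetric solution of
the ordinary or dynamical Yang--Baxter equation, holomorphic and bounded around
the physical strip. We show that in the massive relativistic theory defined by
$S$ the observables of any sufficiently large double cone generate the vacuum
sector. This applies to the restricted $R$-matrices of the elliptic quantum
group $E_{\tau,\eta}(sl_2)$. Under an explicit inequality for the scattering
phases, the same is true of arbitrarily small double cones. The inequality holds
for the $S$-matrices of the $O(N)$ sigma models, $N\ge3$, the sine-Gordon model
with $4\pi<\beta^2\le8\pi$, the sinh-Gordon model, and the kinks of the
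perturbed unitary minimal models. In the first three cases the theory is
asymptotically complete and has the prescribed scattering matrix.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we construct relativistic quantum field theories whose form
factors obey the quantum Knizhnik--Zamolodchikov (qKZ) equations \cite{FR}, or
their dynamical version, the qKZB equations \cite{F}, at level zero.

These equations are built from a solution $S$ of the Yang--Baxter equation and
read
\[
\Psi(\theta_1,\dots,\theta_j-2\pi i,\dots,\theta_n)
=K_j(\theta_1,\dots,\theta_n)\,\Psi(\theta_1,\dots,\theta_n),
\]
where $K_j$ is a product of $n-1$ matrices $S$ and a shift of the dynamical
variable. Much is known about the solutions of such systems. For the elliptic
quantum group, Felder, Tarasov and Varchenko \cite{FTV} wrote solutions as
hypergeometric integrals and computed their monodromy.

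The equations first appeared in quantum field theory \cite{KW,S}. In a theory
with two-particle scattering matrix $S$, they are obeyed by the form factors,
the matrix elements of a local operator between the vacuum and the $n$-particle
states. This derivation presupposes the theory. To recover the theory from
solutions, one has to sum over $n$ and obtain operators that commute at
spacelike distances. Whether this can be done is the existence problem of the
form factor program.

The first main result concerns every $S$ that is holomorphic and bounded around
the physical strip, whether diagonal or not, dynamical or not. We prove that the
local observables of each sufficiently large double cone form a factor of type
III$_1$ which generates the whole vacuum sector. Their form factors solve the
qKZB equations. The restricted elliptic $R$-matrices are examples.

The second main result removes the restriction on the size. It assumes one
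inequality for the derivative of $S$ on the real line, which we call the
exclusion condition. We verify it for the $O(N)$ sigma models, the repulsive
sine-Gordon model, the sinh-Gordon model, and the trigonometric limits of the
restricted elliptic $R$-matrices. Each of these $S$-matrices therefore defines a
massive theory that is local at all scales.

We work in the framework of Schroer \cite{Sch}, Buchholz and Lechner \cite{BL},
and Lechner \cite{L2}. There one starts from operators localized in half-lines,
and the existence of local observables follows from the nuclearity of a certain
map. For one neutral particle with $S(0)=-1$, nuclearity was established in
\cite{L2}. That argument, as corrected in \cite{AL}, covers double cones above a
minimal size. The framework was extended to matrix valued $S$ by Lechner and
Sch\"utzenhofer \cite{LS}. Alazzawi and Lechner \cite{AL} proved the minimal
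size result for diagonal $S$, and reduced the non-diagonal case, the $O(N)$
models included, to a conjecture on analytic intertwiners. Our proof does not
use that conjecture. Local observables of all sizes were known for some constant
$S$-matrices \cite{BL,L1,Ta}. As far as we know, they had not been obtained in
this framework for any non-constant $S$, and none at all had been obtained for
the non-diagonal models above.

The main estimate bounds an $n$-particle form factor by the Boltzmann weight of
a gas of $n$ repelling points. The interaction involves the kernel of the
thermodynamic Bethe ansatz \cite{Z}, and the energy is at least of order
$n^2/\log^3n$. An energy of this order was found by Kozlowski \cite{K}, who
proved convergence of the two-point form factor series of the sinh-Gordon model
from the explicit formulae. We use no formula for form factors. The bound comes
from the maximum principle and the vanishing of form factors at coinciding
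rapidities.

The theories are constructed as nets of algebras of bounded operators. We do not
construct point-like fields, we do not identify the theories with limits of
lattice models, and we do not treat $S$-matrices with bound state poles.

In Section \ref{s2} we define $S$-matrices and the qKZB equations and give
examples. The operator algebras are introduced, and the main theorems stated, in
Section \ref{s3}. In Section \ref{s4} we continue form factors analytically.
Section \ref{s5} contains the exclusion estimate and Section \ref{s6} the proof
of nuclearity. Local observables and their form factors are studied in Section
\ref{s7}.

\section{$S$-matrices, qKZB equations}\label{s2}

\subsection{$S$-matrices}
Fix a finite connected graph with at least one edge. Loops and multiple edges
are allowed. Its vertices $a\in V$ label vacua. Its oriented edges $\alpha$ label
particles, and $\alpha\mapsto\bar\alpha$ is an involution that interchanges the
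left and right ends. Let $\cK_n$ be the Hilbert space with an orthonormal basis
of paths $\alpha_1\dots\alpha_n$, and let $\cK_0=\C^V$. The symbol $\otimes$
denotes concatenation of paths, which is zero if the ends do not match. If $V$
is a point, then $\cK_n=\cK_1^{\otimes n}$. If an operator $X$ on $\cK_2$
preserves both ends of a path, then $X_k$ is its action on the edges $k,k+1$,
and $X^{\alpha\beta}_{\gamma\delta}=\la\alpha\beta,X\,\gamma\delta\ra$. Scalar
products are antilinear in the first argument.

\begin{definition}
An \emph{$S$-matrix} is a function $S(\theta)$, with values in operators on
$\cK_2$ preserving both ends, which has the following properties.
\begin{enumerate}
\item[I.] For some $0<\kappa\le1$, it is holomorphic and bounded in the strip
$-2\kappa<\Im\theta<\pi+2\kappa$.
\item[II.] For real arguments, $S(\theta)^*=S(\theta)^{-1}=S(-\theta)$ and
\[
S_1(\theta)S_2(\theta+\theta')S_1(\theta')
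=S_2(\theta')S_1(\theta+\theta')S_2(\theta).
\]
\item[III.] Crossing symmetry:
$S^{\alpha\beta}_{\gamma\delta}(i\pi-\theta)
=S^{\bar\gamma\alpha}_{\delta\bar\beta}(\theta)$.
\end{enumerate}
\end{definition}

Applying III twice gives
$S^{\alpha\beta}_{\gamma\delta}=S^{\bar\delta\bar\gamma}_{\bar\beta\bar\alpha}$.
Unitarity and Cauchy's estimate give
\begin{equation}\label{near}
\|S(\theta+iy)\|\le e^{C|y|},\qquad\theta\in\R,\quad|y|\le\kappa .
\end{equation}
Throughout, $C$ and $c$ denote positive constants that may change from line to
line. They never depend on the number of particles $n$ or on the operator $A$
under consideration. Note that $\dim\cK_n\le C^n$ for $n\ge1$.

\subsection{qKZB equations}
We call a $\cK_n$-valued function $\Psi$ \emph{symmetric} if, for all $k$,
\begin{equation}\label{exch}
\Psi(\dots,\theta_k,\theta_{k+1},\dots)
=S_k(\theta_{k+1}-\theta_k)\,\Psi(\dots,\theta_{k+1},\theta_k,\dots).
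\end{equation}
For $\Psi$ supported on closed paths, set
$(\Gamma\Psi)^{\alpha_1\dots\alpha_n}=\Psi^{\alpha_2\dots\alpha_n\alpha_1}$.
The \emph{qKZB equations of level zero} consist of \eqref{exch} and
\begin{equation}\label{cyc}
\Psi(\theta_1-i\pi,\theta_2,\dots,\theta_n)
=\Gamma\,\Psi(\theta_2,\dots,\theta_n,\theta_1+i\pi).
\end{equation}
For meromorphic $S$ and $\Psi$ they combine to the difference equations with
step $p=-2\pi i$,
\begin{multline}\label{qkzb}
\Psi(\dots,\theta_j+p,\dots)
=S_{j-1}(\theta_j-\theta_{j-1}+p)\cdots S_1(\theta_j-\theta_1+p)\\
\times\Gamma\,S_{n-1}(\theta_j-\theta_n)\cdots S_j(\theta_j-\theta_{j+1})\,
\Psi(\dots,\theta_j,\dots).
\end{multline}
If $V$ is a point, these are qKZ equations. In general the initial vertex of a
path plays the role of the dynamical variable, and $\Gamma$ shifts it.

\subsection{The exclusion condition}
Let $\chi$ be a real function on $V$. The \emph{gauge transform} $S^\chi$ is
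obtained by multiplying the matrix element of $S(\theta)$ between paths with
vertices $(a,b,a')$ and $(a,b',a')$ by
$e^{i\theta(\chi(a)+\chi(a')-\chi(b)-\chi(b'))}$. It has properties I and II. If
$\Psi$ is symmetric for $S$, then multiplying its component on a path with
vertices $a_0,\dots,a_n$ by
\begin{equation}\label{gauge}
\exp\Bigl(i\sum\nolimits_j\theta_j\bigl(\chi(a_j)-\chi(a_{j-1})\bigr)\Bigr)
\end{equation}
makes it symmetric for $S^\chi$.

\begin{definition}
An $S$-matrix satisfies the \emph{exclusion condition} if $S(0)=-1$ and, for
some gauge transform $\tilde S$ of $S$ and all real $\theta$,
\begin{equation}\label{excl}
-i\,\tilde S(\theta)^{-1}\tilde S'(\theta)\le2\pi\varphi(\theta),\qquad
\varphi(\theta)=\frac1{2\pi}\int_\R\hat\varphi(\omega)e^{i\omega\theta}d\omega,
\end{equation}
where $\hat\varphi$ is a real, even, continuous, integrable function with
$\hat\varphi(\omega)\le1-c\min(1,\omega^2)$.
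\end{definition}

The left side of \eqref{excl} is a Hermitian matrix. If the eigenvectors of
$\tilde S$ do not depend on $\theta$, its eigenvalues are the derivatives of the
scattering phases.

\subsection{Examples}\label{ex}
Properties I--III of the following matrices are well known
\cite{ZZ,LS,ABF,BeL,RS}. We check the exclusion condition. For an even function
$\hat\varphi$, put
\[
\mathsf S[\hat\varphi](\theta)
=-\exp\Bigl(i\int_\R\hat\varphi(\omega)\frac{\sin\omega\theta}{\omega}\,
d\omega\Bigr).
\]
The derivative of its phase is $2\pi\varphi$. In examples (a)--(c), $V$ is a
point.

\smallskip\noindent(a) \emph{The sinh-Gordon model.} Here $\cK_1=\C$, $0<b<1$,
and
\[
S(\theta)=\frac{\sinh\theta-i\sin\pi b}{\sinh\theta+i\sin\pi b}
=\mathsf S[\hat\varphi](\theta),\qquad
\hat\varphi(\omega)=\frac{\cosh(\pi(1-2b)\omega/2)}{\cosh(\pi\omega/2)} .
\]
The exclusion condition holds, with equality in \eqref{excl}.

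\smallskip\noindent(b) \emph{The $O(N)$ sigma model}, $N\ge3$. Here
$\cK_1=\C^N$ and $\bar\alpha=\alpha$. Put $\nu=2\pi/(N-2)$ and
\[
\hat\varphi(\omega)=1-\frac{1-e^{-\nu|\omega|}}{1+e^{-\pi|\omega|}} .
\]
On traceless symmetric tensors, antisymmetric tensors and the invariant tensor,
$S$ acts by
\[
\mathsf S[\hat\varphi],\qquad
\mathsf S[\hat\varphi]\,\frac{i\nu+\theta}{i\nu-\theta},\qquad
\mathsf S[\hat\varphi]\,\frac{i\nu+\theta}{i\nu-\theta}\,
\frac{i\pi+\theta}{i\pi-\theta}.
\]
The rational factors have decreasing phases, so the exclusion condition holds
with this $\hat\varphi$.

\smallskip\noindent(c) \emph{The sine-Gordon model}, $4\pi<\beta^2\le8\pi$. Here
$\cK_1$ has a basis $+,-$, interchanged by the involution. Put
$\xi=\beta^2/(8\pi-\beta^2)\in(1,\infty]$ and
\[
S_0=\mathsf S[\hat\varphi_0],\qquad
\hat\varphi_0(\omega)=\frac{\sinh(\pi(\xi-1)\omega/2)}
{2\sinh(\pi\xi\omega/2)\cosh(\pi\omega/2)} .
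\]
The matrix $S$ acts by $S_0$ on $(++)$ and $(--)$. On the sum and on the
difference of $(+-)$ and $(-+)$ it acts by
\[
S_0\,\frac{\sinh((i\pi+\theta)/2\xi)}{\sinh((i\pi-\theta)/2\xi)},\qquad
S_0\,\frac{\cosh((i\pi+\theta)/2\xi)}{\cosh((i\pi-\theta)/2\xi)} .
\]
The phase of the first ratio decreases. The phase of the second has the positive
derivative $\xi^{-1}\sin(\pi/\xi)/(\cosh(\theta/\xi)+\cos(\pi/\xi))$. Hence
\eqref{excl} holds with
\[
\hat\varphi(\omega)=\hat\varphi_0(\omega)
+\frac{\sinh\pi\omega}{\sinh\pi\xi\omega}
\le\frac{\xi-1}{2\xi}+\frac1\xi<1 .
\]
For $\xi=\infty$, the $SU(2)$ Thirring model, the formulae are understood as
limits.

\smallskip\noindent(d) \emph{Restricted elliptic $R$-matrices.} Let $\xi\ge3$ be
an integer and let the graph be the chain $1,2,\dots,\xi-1$. For $0<x<1$ put
\[
[u]=x^{u^2/\xi-u}\prod_{j\ge0}(1-x^{2u+2\xi j})(1-x^{2\xi(j+1)-2u}),
\]
a multiple of the odd Jacobi theta function of $u/\xi$. Let $W(u)$ act on the
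path $(a\pm1,a,a\mp1)$ by $[1-u]/[1]$, and let
\[
W(u)(a,a\pm1,a)=\frac{[a\pm u]}{[a]}\,(a,a\pm1,a)
+\frac{[u]}{[1]}\frac{\sqrt{[a-1][a+1]}}{[a]}\,(a,a\mp1,a).
\]
These are the weights of \cite{ABF}. Up to normalization and a change of basis,
they form the fundamental $R$-matrix of $E_{\tau,\eta}(sl_2)$ with
$2\eta=1/\xi$, at the values $2\eta a$ of the dynamical variable. Following
\cite{FJMMN}, define for $-1<\Re u<2$
\[
\log\varkappa(u)=\frac{u^2-u}{\xi}\log x+\sum_{k\ge1}
\frac{(x^{2k}+x^{2k(\xi-1)})(1-x^{2ku})(1-x^{2k(1-u)})}
{k(1-x^{2k\xi})(1+x^{2k})}.
\]
Then $\varkappa(1-u)=\varkappa(u)$ and
$\varkappa(u)\varkappa(-u)=[1-u][1+u]/[1]^2$. The entries of $W/\varkappa$ are
products of exponentials $x^{\mathrm{const}\cdot u}$ and holomorphic functions
of $x^u$, so they are bounded on closed substrips. Put
$\tilde S(\theta)=-W(u)/\varkappa(u)$ with $u=\theta/i\pi$. Its gauge transform
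by $\chi(a)=-\log[a]/2\pi$ is an $S$-matrix. In this example \eqref{qkzb} is the
restricted form of the elliptic qKZB system of \cite{FTV}, with all highest
weights equal to $1$.

\smallskip\noindent(e) \emph{Kinks of perturbed minimal models.} In (d) take
$[u]=\sin(\pi u/\xi)$ and $\tilde S=S_0\,W(u)[1]/[1-u]$, with $S_0$ from (c).
The same gauge transform gives the $S$-matrix proposed in \cite{BeL,RS} for the
massive $\phi_{1,3}$ perturbation of the minimal model $(\xi,\xi+1)$. The
eigenvectors of $\tilde S$ are constant, and its eigenvalues are among $S_0$ and
$S_0\sinh((i\pi+\theta)/\xi)/\sinh((i\pi-\theta)/\xi)$. The last ratio has a
decreasing phase. The exclusion condition holds with
$\hat\varphi=\hat\varphi_0\le1/2$.

\section{Operator algebras on the space of symmetric functions}\label{s3}

For one vacuum, the construction of this section is that of \cite{LS}. We give
the proofs, since we allow several vacua.

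\subsection{A space of symmetric functions}
By II, the right sides of \eqref{exch} define unitary operators $s_k$ on
$L^2(\R^n,\cK_n)$ that generate an action of the symmetric group. Let $P$ be the
orthogonal projection onto the space $\cH_n$ of invariants, and let
$\cH=\bigoplus_{n\ge0}\cH_n$. Denote the basis of $\cH_0=\C^V$ by $\Omega_a$, and
set $\Omega=\sum_a\Omega_a$. Let $e_a$ and $e'_a$ be the projections onto paths
with left end $a$ and with right end $a$. The \emph{vacuum sector} of $a$ is
$\cH_{aa}=e_ae'_a\cH$.

Fix a mass $m>0$. The translation $U(y)$, $y=(y^0,y^1)\in\R^2$, multiplies by
$\exp\bigl(im\sum_j(y^0\cosh\theta_j-y^1\sinh\theta_j)\bigr)$. Lorentz boosts
shift all $\theta_j$ by the same real number. This is a positive energy
representation of the Poincar\'e group with a mass gap. The boosts have no
eigenvectors outside $\cH_0$. The formula
\[
(J\Psi)^{\alpha_1\dots\alpha_n}(\theta_1,\dots,\theta_n)
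=\overline{\Psi^{\bar\alpha_n\dots\bar\alpha_1}(\theta_n,\dots,\theta_1)}
\]
defines an antiunitary involution of $\cH$, by II and III.

\subsection{Fields}
For $f\in\cH_1$ and $\Psi\in\cH_n$ put
\[
z^\dagger(f)\Psi=\sqrt{n+1}\,P(f\otimes\Psi),\qquad
z'^\dagger(f)\Psi=\sqrt{n+1}\,P(\Psi\otimes f),
\]
and let $z(f)$, $z'(f)$ be the adjoints on finite-particle vectors. Let $\cD_L$
and $\cD_R$ consist of the $f\in\cH_1$ that extend to Hardy class functions in
$0<\Im\theta<\pi$ and in $-\pi<\Im\theta<0$, respectively. For $f\in\cD_L$ and
$g\in\cD_R$ define
\[
f^\sharp_\alpha(\theta)=\overline{f_{\bar\alpha}(\theta+i\pi)},\qquad
g^\flat_\alpha(\theta)=\overline{g_{\bar\alpha}(\theta-i\pi)},
\]
\[
\phi(f)=z^\dagger(f)+z(f^\sharp),\qquad
\phi'(g)=z'^\dagger(g)+z'(g^\flat).
\]
These operators are linear in $f$ and $g$, and are $O(\sqrt{n+1})$ on $\cH_n$. By
Nelson's theorem on analytic vectors, they are essentially self-adjoint if
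$f=f^\sharp$ and $g=g^\flat$. Let $\cM$ be the von Neumann algebra generated by
the $e'_a$ and the $e^{i\phi'(g)}$, $g=g^\flat$. The algebra $J\cM J$ is generated
by the $e_a$ and the $e^{i\phi(f)}$, $f=f^\sharp$.

\begin{proposition}\label{comm}
The algebras $\cM$ and $J\cM J$ commute, and $\Omega$ is cyclic and separating
for both.
\end{proposition}

\begin{proof}
Clearly $[z^\dagger,z'^\dagger]=[z,z']=0$, $e_a$ commutes with $\phi'$, and
$e'_a$ commutes with $\phi$. For $\Psi\in\cH_n$ we have
$z'^\dagger(g)\Psi=(n+1)^{-1/2}\sum_{k=1}^{n+1}s_k\cdots s_n(\Psi\otimes g)$. The
operator $z(f)$ contracts the first variable, so the terms with $k\ge2$ cancel
in the commutator. Thus on $\cH_n$
\[
[z(f),z'^\dagger(g)]=\sum_{\alpha,\beta}\int_\R
\overline{f_\alpha(\theta)}\,T^\alpha_\beta(\theta)\,g_\beta(\theta)\,d\theta .
\]
Here $T^\alpha_\beta(\theta)$ is the block of
$S_1(\theta_1-\theta)\cdots S_n(\theta_n-\theta)$ with last incoming edge $\beta$
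and first outgoing edge $\alpha$. It is holomorphic and bounded for
$-\pi\le\Im\theta\le0$. For real $t$, properties III and II give
$S^{\bar\alpha\mu}_{\nu\bar\beta}(t+i\pi)
=\overline{S^{\alpha\nu}_{\mu\beta}(t)}$. Therefore
$T^{\bar\alpha}_{\bar\beta}(\theta-i\pi)=T^\alpha_\beta(\theta)^*$ for real
$\theta$, and
\[
[\phi(f),\phi'(g)]=\sum_{\alpha,\beta}\Bigl(\int_\R-\int_{\R-i\pi}\Bigr)
f_{\bar\alpha}(\theta+i\pi)\,T^\alpha_\beta(\theta)\,g_\beta(\theta)\,d\theta=0 .
\]
The exponentials commute, because their series converge on finite-particle
vectors. The $n$-particle component of $\phi'(g_n)\cdots\phi'(g_1)\Omega$ is
$\sqrt{n!}\,P(g_1\otimes\dots\otimes g_n)$, and the other components have fewer
particles. So $\Omega$ is cyclic for $\cM$, and likewise for $J\cM J$. Hence it
is separating for both.
\end{proof}

Decomposing $f$ into $\sharp$-real and imaginary parts, we obtain
\begin{equation}\label{move}
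\la\phi(f)\Phi,A\Phi'\ra=\la\Phi,A\,\phi(f^\sharp)\Phi'\ra
\end{equation}
for $A\in\cM$, $f\in\cD_L$ and finite-particle vectors $\Phi,\Phi'$.

\subsection{Local algebras}
Let $W=\{y^1>|y^0|\}$ be the right wedge, and put $\cM(y)=U(y)\cM U(y)^*$. The
algebra $\cM$ is invariant under boosts. Also $\cM(y)\subset\cM$ for
$y\in\overline W$, since multiplication by $U(y)$ then preserves $\cD_R$ and
commutes with $\flat$. For $y'-y\in W$, the algebra of observables of the double
cone $O=(y+W)\cap(y'-W)$ is
\[
\cA(O)=\cM(y)\cap\cM(y')'.
\]
The \emph{width} of $O$ is the Lorentz length of $y'-y$. The assignment
$O\mapsto\cA(O)$ is increasing and Poincar\'e covariant, and the algebras of
spacelike separated double cones commute. Each $\cA(O)$ commutes with all $e_a$
and $e'_a$. The question is whether $\cA(O)$ contains anything besides scalars.

A linear map from a Banach space to $\cH$ is \emph{nuclear} if it is a sum of
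rank one maps with summable norms. The infimum of these sums is its nuclear norm
$\|\cdot\|_1$. Let $\Delta$ be the modular operator of $(\cM,\Omega)$, and for
$s>0$ let
\[
\Xi(s):\cM\to\cH,\qquad A\mapsto\Delta^{1/4}U(0,s)A\Omega .
\]

\begin{thm}\label{nuc}
For every $S$-matrix there is $s_0\ge0$ such that $\Xi(s)$ is nuclear for all
$s>s_0$. If $S$ satisfies the exclusion condition, one can take $s_0=0$.
\end{thm}

\begin{thm}\label{main}
Let $O$ be a double cone of width greater than $s_0$. Then $\cA(O)$ is a factor
of type {\rm III}$_1$, and $\cA(O)\Omega_a$ is dense in $\cH_{aa}$ for every
vacuum $a$. In Examples {\rm(a), (b), (c), (e)} this holds for every double
cone.
\end{thm}

The theorems are proved in Sections \ref{s6} and \ref{s7}.

\section{Analytic continuation of form factors}\label{s4}

Fix $A\in\cM$ and $n\ge1$, and let $\Psi=(A\Omega)_n$ be the $n$-particle
component of $A\Omega$.

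\subsection{Removing contractions}
The next lemma replaces the calculus of contractions of \cite{L2,AL}. It uses
the classical fact that products of a complex field $\phi_1+i\phi_2$ need no
Wick ordering.

\begin{lemma}\label{dbl}
Let $0\le k\le n$, let $f_1,\dots,f_k\in\cD_L$ and let
$\Phi\in L^2(\R^{n-k},\cK_{n-k})$. Then
\begin{equation}\label{kb}
|\la f_1\otimes\dots\otimes f_k\otimes\Phi,\Psi\ra|
\le C^n\|A\|\,\|f_1^\sharp\|\cdots\|f_k^\sharp\|\,\|\Phi\| .
\end{equation}
Moreover, for $f_1,\dots,f_n\in\cD_L$,
\begin{equation}\label{kn}
\la f_1\otimes\dots\otimes f_n,\Psi\ra
=\la(A^*\Omega)_n,f_n^\sharp\otimes\dots\otimes f_1^\sharp\ra .
\end{equation}
\end{lemma}

\begin{proof}
Double each edge, so that $\cK_n$ becomes $\cK_n\otimes(\C^2)^{\otimes n}$, and
let the involution fix the basis $\epsilon_1,\epsilon_2$ of $\C^2$. If $\Pi$ is
the flip of $\C^2\otimes\C^2$, then $S\otimes\Pi$ is an $S$-matrix. We mark the
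objects belonging to it with a tilde, and identify $\cH$ with the subspace
$\bigoplus\cH_n\otimes\epsilon_1^{\otimes n}$ of $\tilde\cH$.

The $e'_a$ and the fields $\tilde\phi'(g\otimes\epsilon_1)$ generate a
subalgebra of $\tilde\cM$ that preserves $\cH$ and restricts there to $\cM$. The
restriction map is injective, since $\Omega$ is separating for $\tilde\cM$.
Hence $A$ is the restriction of an operator $\tilde A\in\tilde\cM$ with
$\|\tilde A\|=\|A\|$.

Let $v=\epsilon_1+i\epsilon_2$ and $\psi(f)=\tilde\phi(f\otimes v)$. Its adjoint
is $\psi(f)^*=\tilde\phi(f^\sharp\otimes\bar v)$. Since $\la\bar v,v\ra=0$, the
annihilation parts drop out of the products
\begin{align*}
\psi(f_{k+1})\cdots\psi(f_n)\Omega
&=\sqrt{(n-k)!}\;P(f_{k+1}\otimes\dots\otimes f_n)\otimes v^{\otimes(n-k)},\\
\psi(f_k)^*\cdots\psi(f_1)^*\Omega
&=\sqrt{k!}\;P(f_k^\sharp\otimes\dots\otimes f_1^\sharp)\otimes
\bar v^{\otimes k}.
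\end{align*}
Using $\la v,\epsilon_1\ra=1$ and applying \eqref{move} $k$ times, we get
\begin{align*}
\sqrt{n!}\,\la f_1\otimes\dots\otimes f_n,\Psi\ra
&=\la\psi(f_1)\cdots\psi(f_n)\Omega,\tilde A\Omega\ra\\
&=\la\psi(f_{k+1})\cdots\psi(f_n)\Omega,\,
\tilde A\,\psi(f_k)^*\cdots\psi(f_1)^*\Omega\ra .
\end{align*}
For $k=n$ this is \eqref{kn}. In general, linear combinations of the products
$f_{k+1}\otimes\dots\otimes f_n$ are dense, $\|v\|=\sqrt2$, and
$k!\,(n-k)!\le n!$. This gives \eqref{kb}.
\end{proof}

Write $\Psi(\theta)=(2\pi)^{-n/2}\int e^{i\omega\cdot\theta}\hat\Psi(\omega)
d\omega$. For $\lambda\in\R^n$, the symbol $\Psi(\theta-i\lambda)$ denotes the
distribution with Fourier transform $e^{\lambda\cdot\omega}\hat\Psi$, provided
this is tempered. We use the standard theory of Laplace transforms
\cite[Ch.~2]{SW}. The set of such $\lambda$ is convex, and $\Psi$ is holomorphic
over its interior. A holomorphic function with boundary value $\Psi$, defined
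on a convex tube and polynomially bounded near the boundary, is the Laplace
transform of $\hat\Psi$. The logarithms of the $L^2$ and $L^\infty$ norms of
$\Psi(\cdot-i\lambda)$ are convex in $\lambda$. Note that
$\|f^\sharp\|=\|e^{-\pi\omega}\hat f\|$.

\subsection{The modular operator}
\begin{corollary}\label{mod}
On $\cH_n$, the operator $\Delta^{1/2}$ is the shift of all $\theta_j$ by
$-i\pi$. The modular conjugation is $J$. The algebra $\cM$ is a factor of type
{\rm III}$_1$.
\end{corollary}

\begin{proof}
Let $\delta^{1/2}$ be this shift. The $\delta^{it}$ are the boosts. Since
$f_n^\sharp\otimes\dots\otimes f_1^\sharp
=J\delta^{-1/2}(f_1\otimes\dots\otimes f_n)$, formula \eqref{kn} says that
$J\delta^{1/2}A\Omega=A^*\Omega$. In $\cH_0$ this holds because $A$ commutes with
the $e_a$. The subspace $\cM\Omega$ is dense and boost invariant, so it is a core
for $\delta^{1/2}$. Hence $\Delta=\delta$, and $J$ is the modular conjugation.

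If $X\in\cM$ is fixed by the modular group, then $X\Omega\in\cH_0$. As $\Omega$
is separating, $X$ is a linear combination of the $e'_a$. If $X$ is central, it
is therefore a scalar, because the graph is connected. The factor
$e'_a\cM e'_a\ne\C$ has a faithful normal state with trivial centralizer. Such a
factor is of type III$_1$ \cite{Lo}.
\end{proof}

From now on we use the notation
\[
F(\zeta)=\Psi(\zeta_1-i\pi/2,\dots,\zeta_n-i\pi/2),\qquad
\cE(\zeta)=\sum_j\cosh\zeta_j,\qquad h=\frac\kappa{10n}.
\]
By the Corollary, the $n$-particle component of $\Xi(s)$ is
\begin{equation}\label{xin}
\Xi_n(s)A=e^{-ms\,\cE}F\big|_{\R^n}.
\end{equation}

\subsection{A pointwise bound}
Let $T_n$ be the set of $\lambda\in[\pi/8,7\pi/8]^n$ such that
$\lambda_j\le\lambda_i+2h$ for all $i<j$.

\begin{proposition}\label{tube}
The function $\Psi(\theta-i\lambda)$ is holomorphic over the interior of $T_n$,
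and for $\lambda\in T_n$ its norm is at most $(Cn^4)^n\|A\|$.
\end{proposition}

\begin{proof}
Put $\lambda_0=\pi$ and $\lambda_{n+1}=0$. Suppose first that
$\lambda_k-\lambda_{k+1}\ge\varepsilon$ for $0\le k\le n$. Split the Fourier
integral for a component of $\Psi(\theta-i\lambda)$ into unit cubes centered at
the points $\omega\in\Z^n$. Let $\sigma_k=\omega_1+\dots+\omega_k$, $\sigma_0=0$,
and $\sigma=\max_k\sigma_k$. The integral over a cube is the scalar product of
$\Psi$ with a product of functions of one variable. Apply \eqref{kb} with a $k$
at which the maximum is attained. It bounds this integral by
$C^n\|A\|e^{\lambda\cdot\omega-\pi\sigma}$. Now
\[
\lambda\cdot\omega-\pi\sigma
=-\sum_{k=0}^n(\lambda_k-\lambda_{k+1})(\sigma-\sigma_k)
\le-\frac\varepsilon2\sum_j|\omega_j| .
\]
Summing over $\omega$, we find that $\Psi$ is holomorphic over the simplex
$\pi>\lambda_1>\dots>\lambda_n>0$, and that
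\begin{equation}\label{simplex}
\|\Psi(\theta-i\lambda)\|\le(C/\varepsilon)^n\|A\| .
\end{equation}

Next let $w$ be a permutation. By \eqref{exch},
$\Psi(\theta)=S_w(\theta)\Psi(w\theta)$, where $S_w$ has one factor
$S(\theta_j-\theta_i)$ for each pair $i<j$ inverted by $w$. The right side is
holomorphic in $\theta-i\lambda$ if $w\lambda$ lies in the simplex and
$\lambda_j-\lambda_i<\kappa$ for all $i<j$. This convex set has $0$ on its
boundary, so the right side represents $\Psi(\theta-i\lambda)$ there. If
$\lambda_j-\lambda_i\le3h$ for all $i<j$, then \eqref{near} gives
$\|S_w\|\le e^{Chn^2}\le C^n$. So \eqref{simplex} also holds for all such
$\lambda$ whose coordinates are at distance at least $\varepsilon$ from each
other and from $0$ and $\pi$.

Finally let $\lambda\in T_n$. Put $\lambda^\pm_j=\lambda_j\pm tj$ with
$0\le t\le h/n$, and let $\varepsilon=h/4n^3$. The values of $t$ for which two
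coordinates of $\lambda^+$, or two of $\lambda^-$, are closer than $\varepsilon$
form a set of measure at most $2n^2\varepsilon<h/n$. For any other $t$ the
preceding bound applies to $\lambda^+$ and to $\lambda^-$. By convexity it
applies to their midpoint $\lambda$.
\end{proof}

The exchange relation \eqref{exch} holds for $F$ at real points, since
$\Delta^{1/4}A\Omega\in\cH$. By analytic continuation it holds whenever the
arguments on both sides lie in the domain of the Proposition.

\subsection{A bound in $L^2$}
\begin{proposition}\label{l2}
If $|y_j|\le h$ for all $j$, then the $L^2$ norm of $e^{-\cE}F$ on $\R^n+iy$ is
at most $C^n\|A\|$.
\end{proposition}

\begin{proof}
Let $0<\lambda<\pi$. In the Fourier integral over $\omega_1$, use \eqref{kb}
with $k=0$ on $\omega_1<0$ and with $k=1$ on $\omega_1>0$. This shows that
$\Psi$, as a function of its first variable with values in $L^2$ of the others,
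is holomorphic in the strip $-\pi<\Im\theta_1<0$, with
\begin{equation}\label{one}
\sup_{\theta_1\in\R}\|\Psi(\theta_1-i\lambda,\cdot)\|_{L^2}
\le C^n\bigl(\lambda^{-1/2}+(\pi-\lambda)^{-1/2}\bigr)\|A\| .
\end{equation}
Let $\Psi_1=e^{-i\sum\sinh\theta_j}\Psi$. This is the function $\Psi$ of a
translate of $A$ lying in $\cM$. We have
$|e^{-i\sinh(\theta-i\kappa)}|=e^{-\sin\kappa\cosh\theta}$. So \eqref{one} bounds
the $L^2$ norm of $\Psi_1(\cdot-i\lambda)$ by $C^n\|A\|$ at
$\lambda=(\kappa,0,\dots,0)$. Moving the $j$th variable to the first place costs
at most $n$ factors \eqref{near}. Hence the same bound holds when $\kappa$ stands
in any position. By Corollary \ref{mod} it also holds at $\lambda=0$ and at
$\lambda=(\pi,\dots,\pi)$. The convex hull of these points contains every
$\lambda$ with $\lambda_j=\pi/2-h+\mu_j$ and $0\le\mu_j\le2h$, because
$\sum_j\mu_j/\kappa\le1/5$. It remains to note that
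$\Psi_1(\zeta-i\pi/2)=e^{-\cE(\zeta)}F(\zeta)$.
\end{proof}

\section{The exclusion estimate}\label{s5}

In this section $S$ satisfies the exclusion condition.

\subsection{The maximum principle}
For $0\le y\le\pi/4$ put $G_y(\theta)=-\log|\tanh(\theta+iy)|$. This is the Green
function of the strip $|\Im\zeta|<\pi/4$ with pole at $0$. It is nonnegative,
decreases in $y$, and vanishes for $y=\pi/4$. Its Fourier transform is
\begin{equation}\label{green}
\hat G_y(\omega)=\int_\R G_y(\theta)e^{-i\omega\theta}d\theta
=\frac{\pi\sinh(\omega(\pi/4-y))}{\omega\cosh(\pi\omega/4)} .
\end{equation}
Define $E_y=G_y-G_y*\varphi$, and let $E=E_0$.

\begin{thm}\label{gas}
For $A\in\cM$ and real $\theta_1,\dots,\theta_n$,
\[
\|F(\theta_1,\dots,\theta_n)\|
\le(Cn^4)^n\|A\|\exp\Bigl(-\sum_{i<j}E(\theta_i-\theta_j)\Bigr).
\]
\end{thm}

\begin{proof}
Multiplication of $F$ by the factor \eqref{gauge} preserves its norm at real
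points, and changes the bound of Proposition \ref{tube} by at most $C^n$. So we
may assume that $F$ is symmetric for the matrix $\tilde S$ in \eqref{excl}. Since
$\tilde S(0)=-1$, the function $F$ vanishes when two adjacent arguments
coincide. By \eqref{exch} it vanishes when any two arguments in a block of
consecutive real arguments coincide. We may thus take the $\theta_j$ distinct.

For $0\le k\le n$ let
\[
M_k=\sup\|F(\zeta',\theta_1,\dots,\theta_k,\zeta'')\| .
\]
The supremum is over all strings $\zeta'$ of points of $\R-i\pi/4$ and $\zeta''$
of points of $\R+i\pi/4$, of total length $n-k$. By Proposition \ref{tube},
$M_0\le(Cn^4)^n\|A\|$. It suffices to prove that
\begin{equation}\label{step}
M_k\le M_{k-1}\exp\Bigl(-\sum_{j<k}E(\theta_k-\theta_j)\Bigr).
\end{equation}

Fix $\zeta'$ and $\zeta''$. Put $b(\zeta)=\prod_{j<k}\tanh(\zeta-\theta_j)$ and
\begin{align*}
f_-(\zeta)&=F(\zeta',\zeta,\theta_1,\dots,\theta_{k-1},\zeta'')/b(\zeta),
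&-\pi/4&\le\Im\zeta\le0,\\
f_+(\zeta)&=F(\zeta',\theta_1,\dots,\theta_{k-1},\zeta,\zeta'')/b(\zeta),
&0&\le\Im\zeta\le\pi/4 .
\end{align*}
The numerators vanish at the points $\theta_j$, $j<k$. So $f_\pm$ are bounded on
the closed half-strips and holomorphic near them. On the lines
$\Im\zeta=\pm\pi/4$ we have $|b|=1$, and therefore $\|f_\pm\|\le M_{k-1}$.

Near the real axis, \eqref{exch} gives $f_+=Yf_-$, where $Y(\zeta)$ is a product
of the matrices $\tilde S(\zeta-\theta_j)$, $j<k$, acting on consecutive pairs of
edges. For real $\theta$, the matrix $Y(\theta)$ is unitary, and $-iY^{-1}Y'$ is
a sum of unitary conjugates of the matrices on the left of \eqref{excl}. Hence
$-iY^{-1}Y'\le2\pi\rho(\theta)$, where $\rho(\theta)=\sum_{j<k}
\varphi(\theta-\theta_j)$. Write $\zeta=\theta+iy$. At a real point where
$f_-\ne0$ we obtain
\begin{equation}\label{jump}
\partial_y\log\|f_+\|-\partial_y\log\|f_-\|
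=\frac{\la f_-,\,iY^{-1}Y'f_-\ra}{\|f_-\|^2}\ge-2\pi\rho(\theta).
\end{equation}

Let $H(\theta+iy)=(G_{|y|}*\rho)(\theta)$. By \eqref{green} and the
integrability of $\hat\varphi$, this function is bounded and continuous on the
strip, harmonic off the real axis, and zero on the boundary. Its one-sided
derivatives are $\partial_yH(\theta\pm i0)=\mp\pi\rho(\theta)$. For
$\varepsilon>0$ consider
\[
u(\zeta)=\log\|f_\pm(\zeta)\|-H(\zeta)+\varepsilon|y|
-\varepsilon\Re\cosh\zeta,
\]
where the sign is that of $y$. The two definitions agree on the real axis. We
may assume that $f_\pm$ do not vanish identically. The function $u$ is upper
semicontinuous, subharmonic in each open half-strip, and tends to $-\infty$ at
infinity. So it attains its maximum on the real axis or on the boundary of the
strip. At a real point where $u$ is finite, \eqref{jump} shows that
$\partial_yu(\theta+i0)-\partial_yu(\theta-i0)\ge2\varepsilon$. Such a point is
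not a maximum. Hence $u\le\log M_{k-1}+\varepsilon\pi/4$ everywhere. Put
$\zeta=\theta_k$ and let $\varepsilon\to0$. Since
$-\log|b(\theta_k)|-H(\theta_k)=\sum_{j<k}E(\theta_k-\theta_j)$, this is
\eqref{step}.
\end{proof}

\subsection{The energy}
\begin{lemma}\label{energy}
For every $\sigma>0$ there are $c,C$ such that, for $n\ge2$ and $\theta\in\R^n$,
\[
\sum_{i<j}E(\theta_i-\theta_j)+\sigma\cE(\theta)
\ge\frac{c\,n^2}{\log^3n}-Cn\log n .
\]
\end{lemma}

\begin{proof}
Take $y=1/n$. We have $G_0\ge G_y$, and $\|G_0-G_y\|_{L^1}=\pi y$ by
\eqref{green}. Since $\varphi$ is bounded, $E\ge E_y-C/n$. Also
$E_y(0)\le\log n+C$. Adding and subtracting the diagonal terms gives
\[
\sum_{i<j}E(\theta_i-\theta_j)\ge\frac1{4\pi}\int_\R
\hat G_y(\omega)\bigl(1-\hat\varphi(\omega)\bigr)
\Bigl|\sum_je^{i\omega\theta_j}\Bigr|^2d\omega-Cn\log n .
\]
The integrand is nonnegative, so the Lemma holds if $\cE(\theta)\ge n^2$.
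Otherwise all $|\theta_j|\le L=\log(2n^2)$. For $|\omega|\le1/L$ we then have
$|\sum_je^{i\omega\theta_j}|\ge n/2$ and
$\hat G_y(\omega)(1-\hat\varphi(\omega))\ge c\,\omega^2$. So the integral is at
least $c\,n^2/L^3$.
\end{proof}

\begin{corollary}\label{small}
For every $\sigma>0$ there are $c,C$ such that the $L^2$ norm of
$e^{-2\sigma\cE}F$ on $\R^n+iy$ is at most $C\exp(-c\,n^2/\log^3n)\|A\|$ whenever
$n\ge2$ and $|y_j|\le h/2$ for all $j$.
\end{corollary}

\begin{proof}
By Theorem \ref{gas} and Lemma \ref{energy}, $e^{-\sigma\cE}F$ is bounded on
$\R^n$ by $\exp(-c\,n^2/\log^3n+Cn\log n)\|A\|$. By Proposition \ref{tube} it is
bounded on $\R^n+2iy$ by $(Cn^4)^n\|A\|$. On $\R^n+iy$ it is bounded by the
geometric mean of these numbers. The second factor $e^{-\sigma\cE}$ has $L^2$
norm at most $C^n$ there. Terms of order $n\log n$ in the exponent are absorbed
by changing $c$ and $C$.
\end{proof}

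\section{Nuclearity}\label{s6}

\subsection{Counting unordered cells}
A function holomorphic in a strip of width $1/n$ has about $n$ degrees of
freedom per unit length. For $n$ variables this gives a nuclear norm of order
$n^n$. In \cite{L2,AL} a factor $1/n!$ is gained by comparison with
antisymmetric functions, and this is where intertwiners are needed. We gain it
by counting cells up to permutations.

\begin{lemma}\label{cells}
For $\sigma>0$ there are constants $C_\sigma$, tending to $0$ as
$\sigma\to\infty$, with the following property. Let $A\mapsto F_A$ be a linear
map from $\cM$ to symmetric holomorphic functions on the tube
$|\Im\zeta_j|<h/2$. Suppose that the $L^2$ norm of $F_A$ on each subspace
$\R^n+iy$ of the tube is at most $M\|A\|$. Then the map
$A\mapsto e^{-\sigma\cE}F_A|_{\R^n}$ has nuclear norm at most $C_\sigma^nM$.
\end{lemma}

\begin{proof}
Let $\ell=h/2$. For $k\in\Z$, let $I_k$ be the interval of length $\ell$ and $D_k$
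the open disc of radius $\ell$, both centered at $k\ell$. For
$\mathbf k\in\Z^n$, let $I_{\mathbf k}$ and $D_{\mathbf k}$ be the corresponding
products, and let $o(\mathbf k)$ be the number of distinct permutations of
$\mathbf k$.

A point lies in at most two discs, so
$\sum_{\mathbf k}\int_{D_{\mathbf k}}\|F_A\|^2\le(4\ell)^nM^2\|A\|^2$. By
\eqref{exch} and \eqref{near}, a permutation of the arguments changes
$\|F_A\|$ by a factor of at most $e^{C\ell n^2}\le C^n$. Hence the
$o(\mathbf k)$ terms of an orbit are comparable, and
\[
\|F_A\|_{L^2(D_{\mathbf k})}\le C^n\ell^{n/2}o(\mathbf k)^{-1/2}M\|A\| .
\]
The normalized monomials form an orthonormal basis of the holomorphic functions
in $L^2(D_0)$. The $j$th of them has norm at most
$\sqrt{j+1}\,2^{-j}\ell^{-1/2}$ in $L^2(I_0)$. So restriction from $D_0$ to $I_0$
has nuclear norm at most $C\ell^{-1/2}$. Taking tensor products and using
$\dim\cK_n\le C^n$, we see that $A\mapsto F_A|_{I_{\mathbf k}}$ has nuclear norm
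at most $C^no(\mathbf k)^{-1/2}M$.

The restriction of $F_A$ to the union of the permutations of $I_{\mathbf k}$ is
obtained from $F_A|_{I_{\mathbf k}}$ by applying $o(\mathbf k)$ unitary operators
of the symmetric group and adding the results. These have disjoint supports, so
the operation has norm $o(\mathbf k)^{1/2}$. Thus each orbit contributes at most
$C^nM\prod_jb_{k_j}$ to the nuclear norm, where $b_k$ is the maximum of
$e^{-\sigma\cosh\theta}$ on $I_k$. Orbits are multisets of integers, and
$b_k\le e^{-\sigma}$. Therefore
\[
\sum_{\text{orbits}}\ \prod_jb_{k_j}\le\prod_{k\in\Z}\frac1{1-b_k}
\le\exp\Bigl(\frac{\sum_kb_k}{1-e^{-\sigma}}\Bigr).
\]
The sum $\sum_kb_k$ is at most $n$ times a constant depending on $\sigma$. This
gives a finite $C_\sigma$. Since $\cE\ge n$ on $\R^n$, we may take
$C_\sigma=C_1e^{1-\sigma}$ for $\sigma\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{nuc}}
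The map $\Xi_0(s)$ has finite rank. It suffices to show that the nuclear norms
of the maps \eqref{xin} are summable.

For an arbitrary $S$-matrix and $ms>1$, apply Lemma \ref{cells} to $e^{-\cE}F$
with $\sigma=ms-1$. By Proposition \ref{l2},
$\|\Xi_n(s)\|_1\le(C\,C_{ms-1})^n$, where $C$ does not depend on $s$. This is
summable for large $s$.

Now let $S$ satisfy the exclusion condition. Let $s>0$ and $\sigma=ms/3$, and
apply Lemma \ref{cells} to $e^{-2\sigma\cE}F$. Proposition \ref{tube} shows that
$\Xi_1(s)$ is nuclear. For $n\ge2$, Corollary \ref{small} gives
\[
\|\Xi_n(s)\|_1\le C\,C_\sigma^n\exp(-c\,n^2/\log^3n).
\]
This is summable for every $s>0$. \qed

\section{Local observables and their form factors}\label{s7}

\subsection{Proof of Theorem \ref{main}}
For one vacuum, the passage from nuclearity to local observables is due to
\cite{BL,L2}; see also \cite{M}. We give an argument for any number of vacua.
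It starts from the following theorem of Buchholz, D'Antoni and Longo
\cite[Theorem 3.3]{BDL}. \emph{Let $\mathcal N\subset\cM$ be factors, and let
$\Omega$ be cyclic and separating for $\cM$, with modular operator $\Delta$. If
the map $\mathcal N\ni A\mapsto\Delta^{1/4}A\Omega$ is nuclear, then there is a
type {\rm I} factor between $\mathcal N$ and $\cM$.}

Write $\cM_t=\cM((0,t))$ and $\cA_{t,t'}=\cM_t\cap\cM_{t'}'$. By covariance we may
assume that $\cA(O)=\cA_{0,s_2}$. Choose $s_0<s<s_1<s_2$. By Theorem \ref{nuc} and
Corollary \ref{mod}, there is a type I factor $\cL$ with
$\cM_s\subset\cL\subset\cM$. For $t\le0$ and $t'\ge s$ we have
$\cM_t=\cL\,\bar\otimes\,(\cL'\cap\cM_t)$, and hence
\begin{equation}\label{split}
\cA_{t,t'}=(\cL\cap\cM_{t'}')\,\bar\otimes\,(\cL'\cap\cM_t).
\end{equation}
Both tensor factors are factors of type III$_1$, because $\cM$ is. So is
$\cA_{t,t'}$.

The first tensor factor in \eqref{split} lies in $\cA_{0,t'}$, and the second in
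$\cA_{t,s}$. Take $t=s-s_1$ and use induction on the width. It follows that the
translates of $\cA_{0,s_1}$ generate an algebra containing the algebras of all
double cones. The energy is positive and $\Omega_a$ is translation invariant. By
the Reeh--Schlieder argument \cite{SW}, the closure of $\cA_{0,s_2}\Omega_a$
therefore contains $\cB\Omega_a$, where $\cB$ is generated by the algebras of all
double cones in $W$. It remains to identify $\cB$.

The algebra $\cB\subset\cM$ is invariant under the modular group. By Takesaki's
theorem \cite{T} there is a faithful normal conditional expectation
$\mathsf E:\cM\to\cB$. The factor $\cC=\cL'\cap\cM$ lies in
$\cA_{0,s}\subset\cB$. So $\mathsf E(\cL)$ commutes with $\cC$ and is a subalgebra
$\cL_0$ of $\cL$, and $\cB=\cL_0\,\bar\otimes\,\cC$. The range of a normal
conditional expectation on a type I factor is a direct sum of type I factors
\cite{T}. Hence $\cL_0$ is such a sum, and so is
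$\mathcal R=\cL_0'\cap\cL=\cB'\cap\cM$.

The modular group of $\cM$ preserves $\mathcal R$. It restricts to the modular
group of a normal state on $\mathcal R$, which has pure point spectrum because
the state is given by a density matrix. The boosts have no eigenvectors outside
$\cH_0$, so $\mathcal R\Omega\subset\cH_0$. Thus $\mathcal R$ is contained in the
span of the $e'_a$. Conversely, every $e'_a$ commutes with $\cB$. Taking
commutants in $\cL$, we find $\cL_0=\bigoplus_ae'_a\cL e'_a$, and so
$\cB=\bigoplus_ae'_a\cM e'_a$. Finally,
$\cB\Omega_a=e'_a\cM\Omega_a=e'_ae_a\cM\Omega$ is dense in $\cH_{aa}$.

The last assertion of the Theorem follows from Section \ref{ex}. \qed

\subsection{Scattering}
Let $V$ be a point, and let the particles form an irreducible multiplet of a
compact symmetry group of $S$, or a conjugate pair of such multiplets. In this
setting the following is proved in \cite{LS}; see also \cite{AL}. \emph{If
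$\Omega$ is cyclic for the algebra of some double cone, then the incoming
Haag--Ruelle scattering states span $\cH$, as do the outgoing ones, and the
scattering operator is factorized with two-particle matrix $S$.} The wedge
algebra used there is our $\cM$, since the wave functions of real test functions
supported in $W$ are dense among the $g=g^\flat$. Theorem \ref{main} supplies the
hypothesis.

\begin{corollary}
Let $S$ be the scattering matrix of the $O(N)$ sigma model with $N\ge3$, of the
sine-Gordon model with $4\pi<\beta^2\le8\pi$, or of the sinh-Gordon model. There
is a local, Poincar\'e covariant net of von Neumann algebras on two-dimensional
Minkowski space, with a unique vacuum and a mass gap, such that the vacuum is
cyclic for the algebra of every double cone. This theory is asymptotically
complete, and its scattering operator is factorized with two-particle matrix
$S$.
\end{corollary}

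\subsection{Form factors solve the qKZB equations}
For scalar $S$, the form factors of bounded local observables were characterized
by Bostelmann and Cadamuro \cite{BC}. We need only the difference equations.
Denote by $z^\dagger_\alpha(\theta)$ and $z'^\dagger_\alpha(\theta)$ the kernels
of the creation operators.

\begin{thm}\label{ff}
Let $S$ be an $S$-matrix, $O$ a double cone, $A\in\cA(O)$, and
$\Psi_n=(A\Omega)_n$. Then $\Psi_n$ is symmetric and supported on closed paths.
It extends holomorphically to $-\pi<\Im\theta<0$ in its first variable, and to
$0<\Im\theta<\pi$ in its last variable. The boundary values satisfy \eqref{cyc},
as distributions, outside the hyperplanes $\theta_1=\theta_j$, $j\ge2$.
\end{thm}

\begin{proof}
The operator $A$ commutes with all $e_a$ and $e'_a$, which gives the statement on
closed paths. Consider first an arbitrary $A\in\cM$. The continuation in the
first variable is \eqref{one}. Formula \eqref{move} with $\Phi\in\cH_{n-1}$ and
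$\Phi'=\Omega$ reads
\[
\sqrt n\,\la f\otimes\Phi,\Psi_n\ra=\la\Phi,[A,z^\dagger(f^\sharp)]\Omega\ra .
\]
Letting $f$ run over functions with compactly supported Fourier transform, we
find the boundary value
\[
\sqrt n\,\Psi_n^{\alpha\,\cdot}(\theta-i\pi,\cdot)
=\bigl([A,z^\dagger_{\bar\alpha}(\theta)]\Omega\bigr)_{n-1}.
\]
Both sides transform in the same way under translations, so this holds for $A$ in
any $\cM(y)$. By Corollary \ref{mod}, $\cM'=J\cM J$. Conjugating by $J$, we get
for $A$ in any $\cM(y')'$ the continuation in the last variable, with
\[
\sqrt n\,\Psi_n^{\cdot\,\alpha}(\cdot,\theta+i\pi)
=\bi([A,z'^\dagger_{\bar\alpha}(\theta)]\Omega\bigr)_{n-1}.
\]
Both formulae apply to $A\in\cA(O)$. Since $z^\dagger\Omega=z'^\dagger\Omega$, the
difference of their right sides is
$(z'^\dagger_{\bar\alpha}(\theta)-z^\dagger_{\bar\alpha}(\theta))\Psi_{n-2}$, with
$\Psi_{-1}=0$. This distribution is supported where $\theta$ equals one of the
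other variables.
\end{proof}

\begin{remark}
The difference computed in the proof is the condition of \cite{S} on the residues
at the kinematic poles. By Theorems \ref{main} and \ref{ff}, each double cone of
width greater than $s_0$ provides sequences $(\Psi_n)_{n\ge0}$ of solutions of the
qKZB equations that are dense in every vacuum sector. They are the form factors
of bounded operators. The form factor series of the two-point functions of these
operators therefore converge absolutely at all separations, and their sums obey
locality.
\end{remark}

\end{document}
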